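\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bb}{\mathfrak b}
\newcommand{\lalg}{\mathfrak g}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\M}{\mathsf M}
\newcommand{\HH}{\mathsf H}
\newcommand{\bH}{\bar{\mathsf H}}
\newcommand{\bp}{\bar\psi}
\newcommand{\trn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[A continuum limit for 4D Yang--Mills with quarks]{A continuum limit for 4D Euclidean Yang--Mills theories with quarks}
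\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum chromodynamics is expected to have a continuum limit because its coupling vanishes logarithmically at short distances. This article constructs subsequential continuum limits of Wilson's lattice theory with dynamical quarks, on a 4D torus of any size. The gauge group may be any compact simple Lie group, and the number of flavors any even number allowed by asymptotic freedom. The limit is described by its gauge covariant regularizations at all scales. At short distances its gluon and quark correlations approach those of free fields, and the size of the gauge field is given by the one-loop running coupling, including the contribution of the quarks. The proof is a renormalization group argument in which large fields are controlled by a linear penalty and a block averaging that contracts the $\ell^1$ norm of the curvature.
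\end{abstract}

\maketitle

\section{Introduction}

The strong interaction is described by a 4D Yang--Mills field coupled to fermions. Cao and Chatterjee \cite{CC} built a state space for the pure gauge field in 3D, reduced the existence of continuum limits on it to a tightness estimate, and explained why their method stops short of 4D. Here we prove the corresponding compactness statement in 4D with the fermions present, and determine the short distance behavior of the limits. We begin with the model.

\subsection{Lattice gauge theories with quarks}
Let $G\subseteq \mathrm U(N)$ be a compact connected Lie group with simple Lie algebra $\lalg$, normed by $|X|^2=\Tr X^*X$. Let $R$ be an irreducible unitary representation of $G$, and let $N_f\ge0$ be even. Define $c_G,c_R$ by $-\Tr(\ad X)^2=c_G|X|^2$ and $-\Tr R(X)^2=c_R|X|^2$. We assume that
\begin{equation}\label{eq:b}
\bb:=\frac{11c_G-4N_fc_R}{24\pi^2}>0.
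\end{equation}
For $\mathrm{SU}(3)$ with its defining representation, this means $N_f\le16$.

Consider a lattice of mesh $\epsilon$ in the torus $(\R/M\Z)^4$. A gauge field $U$ assigns $U_e\in G$ to each edge, and $U_P$ is its holonomy around a plaquette $P$. Each site carries Grassmann variables $\psi,\bp$ indexed by $\mathbb C^4\otimes R\otimes\mathbb C^{N_f}$, antiperiodic in all directions. As an argument of a function, $\psi$ stands for both. Let $\gamma_\nu$ be Hermitian Dirac matrices and $T_\nu$ the covariant shifts by one edge. Wilson's theory \cite{Wi} is the density
\begin{gather*}
\rho^{\beta,m}(U,\psi)=\exp\Big(-\beta\sum_P\re\Tr(1-U_P)-\bp(D_0^U+m)\psi\Big),\\
D_0^U=\frac12\sum_{\nu=1}^4\big[\gamma_\nu(T_\nu-T_\nu^{-1})+2-T_\nu-T_\nu^{-1}\big],
\end{gather*}
with respect to Haar measure and the Berezin integral. Since $\gamma_5D_0^U\gamma_5=(D_0^U)^*$ and $N_f$ is even, $\int\rho^{\beta,m}d\psi\ge0$.

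\subsection{Continuum states}
In \cite{CC}, a rough gauge field is identified with the family of its regularizations under the Yang--Mills heat flow. We use the same idea with a discrete semigroup. In Section \ref{sec:block} we fix an odd integer $\ell$ and define a local gauge covariant map $\mc B$ from gauge fields of mesh $\epsilon$ to gauge fields of mesh $\ell\epsilon$, and a covariant block average $q_U$ of quark fields. Write $|\psi'-q_U\psi|^2=(\bp'-\bp q_U^*)(\psi'-q_U\psi)$. For $z>0$, let $\mc T_z\rho(V,\psi')$ be the density of the pushforward under $V=\mc BU$ of
\[
\Big(\int\rho(U,z\psi)\,e^{-|\psi'-q_U\psi|^2}d\psi\Big)dU .
\]
The factor $z$ is the field strength renormalization of the quarks.

\begin{definition}
A \emph{continuum state} is a sequence $(\varrho_j)_{j\ge j_0}$ of bounded gauge invariant densities on the lattices of mesh $\ell^{-j}$, each of total integral one, such that $\int\varrho_jd\psi\ge0$ and $\varrho_j$ is proportional to $\mc T_{z_j}\varrho_{j+1}$ for some $z_j>0$.
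\end{definition}

By Kolmogorov's theorem, a continuum state gives a probability measure on the space $\mc X$ of gauge orbits of sequences $(V_j)$ with $V_j=\mc BV_{j+1}$. The Wilson loops of the $V_j$ are the regularized Wilson loop observables. The state also gives an expectation $\langle\mc O\rangle=\int\mc O\varrho_j$ to every bounded function $\mc O$ of the gluon and quark fields of mesh $\ell^{-j}$.

\subsection{Free fields}
The Maxwell field on $\R^4$ is the projection of $\lalg$-valued $2$-form white noise onto the exact forms. For a plaquette $P$ of $\Z^4$, let $f(P)$ be its flux through $P+x$, averaged over $x\in[-\frac12,\frac12]^4$. Independently, let $\psi$ be the Gaussian Grassmann field on $\Z^4$ whose covariance is the massless Dirac propagator averaged over unit cubes, plus $\ell/(\ell-1)$ times the identity. Write $\E_\infty$ for the joint expectation.

Fix a box $\Omega\subset\Z^4$. A \emph{test observable} is a bounded continuous function $\ms O(f,\psi)$ of the fields in $\Omega$, with values in the even Grassmann algebra, that is invariant under constant gauge transformations. It defines a gauge invariant function $\ms O^{\epsilon}$ of fields $(V,\psi)$ of mesh $\epsilon$: pass to the axial gauge on $\epsilon\Omega$ and put
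\[
f=\sqrt{\bb\log(1/\epsilon)}\;d(\log V),
\]
where $d$ is the lattice coboundary.

\subsection{The main result}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:b}. There are meshes $\epsilon_0>\epsilon_1>\cdots$, which are negative powers of $\ell$, and numbers $\beta^{(I)},m^{(I)},z_j^{(I)}$ with
\[
\beta^{(I)}\sim\bb\log(1/\epsilon_I),\qquad m^{(I)}\to0,\qquad \lim_{j\to\infty}\sup_I|z^{(I)}_j-1|=0,
\]
such that the following holds for every integer $M\ge1$. Start from $\rho^{\beta^{(I)},m^{(I)}}$ on the lattice of mesh $\epsilon_I$ in $(\R/M\Z)^4$, apply the maps $\mc T_{z_j^{(I)}}$, and let $\varrho_j^{(I)}$ be the normalized density obtained at mesh $\ell^{-j}\le\epsilon_0$.
\begin{enumerate}
\item[(a)] For each $j$, the densities $\varrho_j^{(I)}$ are bounded uniformly in $I$. Consequently every subsequence has a further subsequence along which they converge weak-$*$ in $L^\infty$, for all $j$, to a continuum state.
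\item[(b)] Every such limit is asymptotically free: for every test observable,
\[
\lim_{i\to\infty}\langle\ms O^{\epsilon_i}\rangle=\E_\infty\ms O .
\]
\end{enumerate}
\end{theorem}

By (b), the limiting gauge field is not flat and the quarks propagate. Holonomies at scale $\epsilon_i$ have size $(\bb\log(1/\epsilon_i))^{-1/2}$, whereas for a free field their size would not depend on the scale. The value of $\bb$ records both the self-interaction of the gluons and their interaction with the quarks.

\begin{remark}
We do not prove uniqueness of the limit, Euclidean invariance, the existence of an infinite volume limit, or a mass gap.
\end{remark}

\subsection{Related literature}
Asymptotic freedom was discovered by Gross and Wilczek \cite{GW} and Politzer \cite{Po}. For the pure gauge field in 4D, Ba{\l}aban \cite{Ba} proved ultraviolet stability bounds as long as the effective couplings stay small. See also Federbush \cite{Fe} and Magnen, Rivasseau and S\'en\'eor \cite{MRS}. OpenAI has recently announced a continuum limit of Wilson's Yang--Mills theory for every compact simple group, as reported in \cite{R1,R2}. We know that work only through these reports, which describe it as concerning Yang--Mills theory, and we use nothing from it. We claim no novelty for $N_f=0$.

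With matter fields, the nearest results known to us are in lower dimensions. Dimock \cite{Di} proved ultraviolet stability of QED in 3D, and Bringmann, Cao, Hairer and Zhao \cite{BCHZ} constructed the non-Abelian Yang--Mills--Higgs measure in 2D. We know of no earlier construction in 4D with dynamical quarks and a fixed gauge group.

The proof borrows many ideas. Covariant block averages and expansions about constrained minimizers come from Ba{\l}aban, and changing the block map for large fields comes from Federbush. Polymer activities with a contraction estimate on small sets are due to Brydges and Yau \cite{BY}, and assigning a small polymer to a single block appears in \cite{AKM}. Integrating over cubes one color at a time goes back to Olivieri and Picco \cite{OP}. The fermionic block transformation was studied in \cite{BOS}, and Gram bounds are used as in \cite{GK}. Reading off $\bb$ from a constant Abelian background is classical \cite{Ni}, and the tuning argument is a version of the method of covering relations \cite{ZG}.

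Our treatment of large fields is different. We keep only a penalty that is linear in the curvature. In 4D such a penalty improves under blocking, so that large fields are handled by one pointwise inequality (Lemma \ref{lem:stab}) and need not be followed through several scales.

\subsection{Organization of the paper}
Section \ref{sec:free} defines the block maps and describes the free theory. Section \ref{sec:step} carries out one renormalization step. Section \ref{sec:flow} computes the change of the coupling in that step. Section \ref{sec:end} proves Theorem \ref{thm:main}. The lemmas of Section \ref{sec:free} are proved in the appendices.

\section{Block averaging and the free theory}\label{sec:free}

The lattice of \emph{level} $k$ is $\ell^k\Z^4$, with sup-distances measured in its own mesh. A site $x$ is identified with the cube of finer sites centered at it, and $1_x$ is restriction to that cube. For $u\in G$, $|u|$ is the geodesic distance to the identity and $\log u$ is the shortest logarithm. Statements about densities hold almost everywhere. Constants $C,c$ never depend on the level.

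\subsection{The block maps}\label{sec:block}
The \emph{mean} of nearby elements $u_i\in G$ is the nearby solution $v$ of $\sum\log(u_iv^{-1})=0$. It is analytic and commutes with inversion and with left and right multiplication. Fix a large odd $\ell$, and then a small $\delta>0$.

Let $B$ be a block of side $\ell$. A site of $B$ and an ordering of the axes determine an axial spanning tree, and hence a parallel transport $J(x)$ between the center and each $x\in B$. We choose one \emph{frame} $J$ as follows. If $|U_P|\le\delta$ throughout $B$, take the mean of these transports over all axial trees. Otherwise take the tree that minimizes $\sum_{e\subset B}|Y_e|$, where $Y_e=J(x)U_eJ(y)^{-1}$ for $e=(x,y)$.

Define $Y_e$ by the same formula on the $\ell^3$ edges joining two neighboring blocks. If these $Y_e$ are within $\delta$ of each other, $\mc BU$ on the corresponding coarse edge is their mean. Otherwise it is the $Y_e$ that minimizes $\sum_{e'}|Y_eY_{e'}^{-1}|$. Off a null set the numbers $|U_P|$, and likewise the numbers $|Y_eY_{e'}^{-1}|$, are distinct, and we use their ordering to break ties in a way that respects the lattice symmetries. Finally let
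\[
q_U\psi(B)=\ell^{-5/2}\sum_{x\in B}R(J(x))\psi(x),\qquad q=q_{U\equiv1}.
\]
For a form $\omega$, let $Q\omega$ be the coarse form whose value on a coarse cell is the sum of $\omega$ over that cell, averaged over its translates by the sites of the central block. Then $dQ=Qd$, and $\|Q^k\|\le\ell^{k(i-2)}$ on $i$-forms.

\begin{lemma}\label{lem:block}
\begin{enumerate}
\item[(i)] Fix a spanning tree in each block. There is a local bijection, preserving Haar measure, between $U$ and the triple consisting of the tree edges, $V=\mc BU$, and a $G$-valued field $\xi$. The variables $\xi$ are attached to coarse sites and transform by conjugation there.
\item[(ii)] Near $U=1$ this bijection is analytic. If $U=e^A$, the linear part of $\log V$ is $Q(A+d\varphi)$ with $\varphi$ a local linear function of $A$. For commuting $A$ of small curvature the linear formula is exact.
\item[(iii)] For every set $\Omega$ of coarse plaquettes, $\sum_{P\in\Omega}|V_P|\le\ell^{-1/2}\sum|U_{P'}|$, where $P'$ ranges over the plaquettes within the four blocks at the corners of some $P\in\Omega$.
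\end{enumerate}
\end{lemma}

Wilson's density is invariant under lattice translations, the hypercubic group (acting on spinors through its double cover), flavor rotations, and the antilinear involution that takes $\bp\mc A\psi$ to $\bp\gamma_5\mc A^*\gamma_5\psi$. So are its images under the maps $\mc T_z$. We call these, together with gauge invariance, \emph{the symmetries}.

\subsection{Minimizers}
Call a family of operators \emph{decaying} if the norm of its part between $x$ and $y$ is at most $Ce^{-c|x-y|}$, where $x,y$ are sites of the coarser lattice involved. Let $\ms P_k$ be the orthogonal projection of level $0$ two-forms onto $d(\ker Q^k)$.

\begin{lemma}\label{lem:M}
There are decaying operators $\M_k$ from $2$-forms of level $k$ to $2$-forms of level $0$ such that $Q^k\M_k=1$, $\ms P_k\M_k=0$, $\|\nabla\M_k\|\le C\ell^{-k}$, and $\M_kQ^k=1-\ms P_k$ on exact forms. They map constant forms to constant forms.
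\end{lemma}

Let $k'>k$ and $L=\ell^{k'-k}$. If $\omega=\M_{k'}F'$ and $F^*=Q^k\omega$, the Sobolev inequality $\|\omega\|_4\le C\|\nabla\omega\|_2$ and the Poincar\'e inequality give
\begin{equation}\label{eq:sob}
\Big(\sum_{x\text{ of level }k}\|1_x\omega\|_2^4\Big)^{1/4}+\|F^*\|_4+\|\nabla F^*\|_2+\|\omega-\ell^{-2k}F^*\|_2\le CL^{-1}\|F'\|_2 .
\end{equation}
In the last term $F^*$ is extended to be constant on blocks.

For the quarks, start from the free operator $D_0$ and put
\[
\HH_j=(D_j+q^*q)^{-1}q^*,\qquad \bH_j=q(D_j+q^*q)^{-1},\qquad D_{j+1}=1-q\HH_j .
\]
Write $\HH=\HH_k\cdots\HH_{k'-1}$ and $\bH=\gamma_5\HH^*\gamma_5$. Define mass operators by $\dot D_0=1$ and $\bH_j\dot D_j\HH_j=\ell\dot D_{j+1}$.

\begin{lemma}\label{lem:D}
The operators $D_k,\dot D_k$ are decaying. Their symbols satisfy $\dot D_k(0)=1$, $D_k(\theta)=i\gamma\cdot\theta+O(|\theta|^2)$, $|D_k(\theta)^{-1}|\le C/|\theta|$ and $\re D_k(\theta)\ge c|\theta|^2$. Moreover
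\begin{equation}\label{eq:H}
|\HH(x,y)|\le CL^{-3/2}e^{-c|x/L-y|},\qquad\|\nabla\HH\|\le CL^{-1/2},\qquad\|\nabla^2\HH\|\le CL^{-1}.
\end{equation}
\end{lemma}

\subsection{Fluctuation coordinates}\label{sec:coord}
Let $F_j$ be an exact form of level $j$ and $F_{j+1}=QF_j$. The linearization of $\xi$ is gauge invariant, so it has the form $\xi_j=\ms XF_j$ with $\ms X$ local. Let $\ms Y\xi$ be the linearized curvature of the field with coordinates $(V=1,\xi)$. Then $\ms X\ms Y=1$, and by Lemma \ref{lem:block}(ii) the range of $\ms Y$ is $d(\ker Q)$. Thus $\ms Y^*\M_j^*\M_j\ms Y\ge c$. Also $\re(D_j+q^*q)\ge c$, by the Poincar\'e inequality in a block.

Partition level $j+1$ into \emph{tiles}, cubes of some side $s$, and give them $\ell^4$ colors according to their positions modulo $\ell$. Gaussian elimination, one color at a time, gives
\[
\ms Y^*\M_j^*\M_j\ms Y=\ms C_j^*\ms C_j,\qquad D_j+q^*q=\ms L_j\ms U_j ,
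\]
where the factors are triangular in the colors and their diagonal blocks have real part at least $c$. The factors and their inverses are decaying, uniformly in $s$. Indeed they are obtained by boundedly many products, inverses and square roots, and these operations preserve decay by the Combes--Thomas argument. Put
\begin{equation}\label{eq:zeta}
\begin{gathered}
\zeta_j=\ms C_j(\xi_j-\ms XQ^j\M_{j+1}F_{j+1}),\\
\eta_j=\ms U_j(\psi_j-\HH_j\psi_{j+1}),\qquad\bar\eta_j=(\bp_j-\bp_{j+1}\bH_j)\ms L_j .
\end{gathered}
\end{equation}
By Lemma \ref{lem:M}, $E_j=\M_j\ms Y\ms C_j^{-1}$ is an isometry onto the range of $\ms P_{j+1}-\ms P_j$, and $\M_jF_j-\M_{j+1}F_{j+1}=E_j\zeta_j$. Collect the levels $k\le j<k'$, and mark fields of level $k'$ with a prime. Then
\begin{gather}
\M_kF=\M_{k'}F'+E\zeta,\label{eq:dec}\\
\bp D_k\psi+\sum_j|\psi_{j+1}-q\psi_j|^2=\bp'D_{k'}\psi'+\bar\eta\eta,\label{eq:decf}
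\end{gather}
where $E$ is an isometry whose range is orthogonal to that of $\M_{k'}$. We write $\psi=\HH\psi'+\ms G\eta$, and similarly for $\bp$.

For $\alpha>0$, the \emph{free law} $\E_k$ is the law of $Q^k\omega$ and $\psi$, where $\omega$ is white noise of variance $1/\alpha$ projected onto exact forms and $\psi$ has covariance $D_k^{-1}$. By \eqref{eq:dec} and \eqref{eq:decf}, it is obtained by giving $(F',\psi')$ the law $\E_{k'}$ and $(\zeta,\eta)$ the independent weight $e^{-\alpha|\zeta|^2/2-\bar\eta\eta}$. For $\alpha=1$, dominated convergence in Fourier space shows that $\E_k\to\E_\infty$ on each box (see \eqref{eq:Dinv} for the quarks).

\section{The renormalization step}\label{sec:step}

\subsection{Preliminaries}
Fix a large constant $\kappa$. Given a small $g>0$, put
\[
\sigma=\log g^{-2},\qquad w=\sigma^{\kappa^2},\qquad p=\sigma^{\kappa^3},\qquad\Lambda=e^{\sqrt\sigma},
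\]
and let $r$ be the power of $\ell$ in $[\sigma^2,\ell\sigma^2)$. A step goes from level $k$ with parameter $g$ to level $k'$ with parameter $g'$, where
\begin{equation}\label{eq:scheme}
L=\ell^{k'-k}\in[\sigma'^\kappa,\ell\sigma'^\kappa),\qquad g^{-2}=g'^{-2}+\bb\log L .
\end{equation}
The number $g$ only sets units and thresholds. The actual inverse coupling will be $\beta=\alpha g^{-2}$ with $\alpha$ of order one.

The exponents $C$ in $r^C$, $L^C$ and $w^C$ will not depend on $\kappa$, so that $r^C\ll L$, $L^C\ll w$ and $w^C\ll p$. We write $\lambda$ for any bound of the form $\exp(C_\kappa(\log\sigma)^2)$. Thus $p^C\le\lambda=\Lambda^{o(1)}$ and $\Lambda=g^{-o(1)}$. Also $e^{-cr}=O(g^\infty)$, meaning that it is smaller than every power of $g$. All assertions are for $g$ sufficiently small.

Give each generator $\psi(x,v)$ or $\bp(x,v)$, with $v$ a unit vector, the weight $w$. The norm $\|\cdot\|$ of a Grassmann element is the infimum of $\sum|\text{coefficient}|\cdot\prod\text{weights}$ over its expansions in monomials. It is submultiplicative and gauge invariant. It does not increase when each generator is replaced by a linear combination whose norm is at most its weight. The variables $\psi'$ have weight $w'$ and the variables $\eta$ have weight $1$. By Gram's inequality, a Gaussian expectation is a contraction if the operator norm of the covariance is at most the square of the weight. All our functions contain equally many $\psi$ and $\bp$ in each term.

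\subsection{Regular densities}
For $U$ of level $k$ let $F(P)=g^{-1}\log U_P$, and let $F(x)$ collect the six plaquettes based at $x$. Parallel transports are along a fixed translation invariant family of shortest paths. Let $F^{(x)}$ be $F$ restricted to distance $r/100$ from $x$ and transported to $x$. Define
\[
\Phi_x=1_x\M_kF^{(x)},\qquad\phi_x=|\Phi_x|+|F(x)|1_{\{|F(x)|>\Lambda^2\}},\qquad h(t)=\tfrac12\min(t^2,pt),
\]
where $|\cdot|$ is the $\ell^2$ norm. We have
\begin{equation}\label{eq:Fphi}
|F(x)|\le1+4\max_{|y-x|\le r/50}\phi_y,\qquad\phi_x\le C\max_{|y-x|\le r/100}|F(y)|.
\end{equation}
The first bound is clear if $|F|>\Lambda^2$ somewhere within distance $r/50$. Otherwise the transports are $1+O(g\Lambda^3)$ in an axial gauge, and it follows from $Q^k\M_k=1$. For a kernel $D$, let $D^U$ be $D$ cut off at distance $r/100$ with parallel transports inserted.

A site with $\phi_x>p$ is a \emph{hole}. The \emph{cells} are the cubes of side $r$ centered on $r\Z^4$. For a set $X$ of cells, $X^+$ is the union of the cells that equal or touch a cell of $X$. Two cells $\Delta,\Delta'$ are \emph{adjacent} if $\Delta^+$ and $\Delta'^+$ share a cell, and connectedness refers to this relation. A cell $\Delta$ is \emph{small} if it contains no hole and $|F|\le5p$ on $\Delta^+$. By \eqref{eq:Fphi}, every other cell is within distance $2r$ of a hole. Let $\nu(X)$ be the number of cells of $X$ that are not small.

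On a box where $|F|\le5p$, write $U=e^{gA}$ in the axial gauge and put $f=dA$. A gauge invariant function is then a function $u(f,\psi)$ invariant under constant gauge transformations. Let
\[
\trn u=\sup_f\frac{\|u(f)\|}{(1+|f|)^4}.
\]
Polynomials are defined for all exact $f$, and their degree counts $f$, $\psi$ and $\bp$ together. Remainders are extended by zero. By averaging over $G$, each term in the decompositions below may be taken invariant.

\begin{definition}\label{def:reg}
Consider densities $\rho$ of level $k$ that have the symmetries, one on each rectangular torus whose sides are multiples of $\ell^2r$, with periodic or antiperiodic quarks. They are \emph{regular with parameters} $(g,\beta,\mu)$ if, with $\alpha=\beta g^2$ and a constant $\mc C\ne0$,
\begin{equation}\label{eq:rep}
\rho=\mc C^{\#\text{cells}}\exp\Big(-\alpha\sum_xh(\phi_x)-\bp(D_k+\mu\dot D_k)^U\psi\Big)\,\Xi,\qquad\Xi=\sum_XK(X).
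\end{equation}
Here $K(\emptyset)=1$, and $K(X)$ is a gauge invariant function of the fields in $X^+$. It is multiplicative over connected components, covariant under translations by cells, and independent of the torus when $X^+$ lies in a box of less than half its sides. We require the following bounds.
\begin{enumerate}
\item[(R1)] If $X$ is connected, $\|K(X)\|\le g^{0.9|X|+0.05-\nu(X)}$.
\item[(R2)] When $\Delta$ is small, $u_\Delta:=\log(1+K(\Delta))=u^{\rm I}+u^{\rm II}+u^{\rm III}$, where $u^{\rm I}$ is a polynomial of degree at most $3$ that is odd in $f$, $u^{\rm II}$ is a polynomial of degree at most $4$, and
\[
\trn{u^{\rm I}}\le g\Lambda,\qquad\trn{u^{\rm II}}\le g^2\Lambda^4,\qquad\trn{u^{\rm III}}\le g^{9/4}.
\]
\item[(R3)] When $\Delta,\Delta'$ are adjacent and small, and $|F|\le5p$ on the smallest box containing $\Delta^+\cup\Delta'^+$, the function $u_{\Delta\Delta'}:=K(\{\Delta,\Delta'\})-K(\Delta)K(\Delta')$ is a polynomial of degree at most $4$ with $\trn\cdot\le g^2\Lambda^3$, plus a remainder with $\trn\cdot\le g^{5/2}$.
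\end{enumerate}
\end{definition}

Wilson's density is regular with $\mu=m$ if $\frac13\le\alpha\le3$. Indeed $\M_0=1$, and we take $K(X)=\prod_{\Delta\in X}(e^{u_\Delta}-1)$, where $u_\Delta$ is $\alpha\sum_{x\in\Delta}h(\phi_x)$ minus the Wilson action of the plaquettes based in $\Delta$. Taylor expansion gives (R2). At sites with $|F(x)|>\Lambda$ the Wilson action exceeds $c|F(x)|^2\ge\alpha h(\phi_x)$, so $u_\Delta\le1$ always. This gives (R1).

\begin{prop}\label{prop:step}
Let $\rho$ be regular with $\frac13\le\alpha\le3$ and $|\mu|\le g^2\Lambda^6$. There are real numbers $\beta',\mu',z$ with
\[
|\beta'/\beta-1|+|\mu'-L\mu|+|z-1|\le g^2\Lambda^5
\]
such that $\rho'=\mc T_1^{k'-k-1}\mc T_z\rho$ is regular with parameters $(g',\beta',\mu')$. If $\beta$, $\mu$, $K$ and the polynomials in {\rm(R2), (R3)} depend continuously on a parameter, pointwise in the fields, then so do their primed versions.
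\end{prop}

The rest of this section is the proof. Cells of level $k'$ are denoted by $c$, and distances are now in units of level $k'$. Until Section \ref{sec:choice}, $\beta'/\beta-1$, $\mu'$ and $z-1$ are arbitrary numbers of size at most $g^2\Lambda^7$.

\subsection{A reference measure of finite range}\label{sec:ref}
By Lemma \ref{lem:block}(i), $\rho'(V,\psi')$ is an integral over the variables $\xi_j$ and $\psi_j$, $k\le j<k'$, with the tree edges set to $1$. Take tiles of side $s=r'/\ell^7$. We use \eqref{eq:zeta} for nonlinear fields, with three changes:
\begin{itemize}
\item $\xi_j$ and $F_{j+1}$ mean $g^{-1}$ times the logarithms of the group variables;
\item matrix entries are kept only between tiles that are equal or touch;
\item all variables in the formula for a tile are first transported to its center, using the gauge field of level $j+1$ for $\zeta_j$ and of level $j$ for $\eta_j,\bar\eta_j$.
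\end{itemize}

Distinct tiles of one color do not touch. Hence, for every $U$, the passage from $(\psi_j)$ to $(\eta,\psi')$ is triangular with constant determinant. This map and its inverse have $\ell^1$ and $\ell^\infty$ operator norms at most $L^C$.

Similarly, in a tile $t$ we have $\zeta_t=\ms C_{tt}(g^{-1}\log\xi_t)-s_t$, up to transports, where $s_t$ depends only on coarser levels and earlier colors. Sample the $\xi_t$ successively, given $V$. With probability $e^{-L}$, or if $|s_t|>g^{-1/2}$, use Haar measure. Otherwise sample $\zeta_t$ with density proportional to $e^{-\alpha|\zeta_t|^2/2}1_{\{|\zeta_t|\le g^{-1/2}\}}$ and solve for $\xi_t$. We realize this with one independent random seed per tile. There are only $\ell^4$ colors and the levels shrink geometrically, so $U$ and $\psi$ at a point depend only on $V$, $\psi'$, $\eta$ and the seeds within distance $r'/100$.

Let $P_c$ be the product, over the tiles in $c$, of these conditional densities with respect to Haar measure. There are at most $CL^4$ such tiles, so $P_c\ge e^{-L^6}$. Let $\mc N_0$ be the product of the Gaussian normalization constants, so that $|\log\mc N_0|\le L^5$. Write $\E$ for expectation over the seeds, and over $\eta$ with weight $e^{-\bar\eta\eta}$.

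We will often \emph{linearize}. Suppose that $|F|\le5\Lambda$ on a box of side $O(r')$, and write $U=e^{gA}$ in the axial gauge. The maps from $gA$ to $(\log V,g\zeta)$ and back are compositions of $O(\log\sigma)$ maps that are analytic and bounded by $r^C$ on balls of radius $r^{-C}$. Their derivatives of each fixed order are therefore bounded by $\lambda$, and the same holds for $g\Phi$, $g'\Phi'$ and the quark kernels. At distance $cr'$ from the boundary, their linear parts are the maps of Section \ref{sec:free}, applied to $A$ extended by zero, up to $O(g^\infty)$. In particular \eqref{eq:dec} and \eqref{eq:decf} hold there up to $O(g\Lambda^C)$.

\subsection{Stability}
We now write the integrand as the reference measure times local factors. Let $\Pi$ be the orthogonal projection onto the range of $\M_{k'}$. It is decaying, since $\M_{k'}^*\M_{k'}\ge1$. By \eqref{eq:sob},
\begin{equation}\label{eq:Pi}
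\|\Pi1_x\|\le CL^{-1}\quad\text{for every site $x$ of level $k$}.
\end{equation}
The nonnegative quadratic forms
\[
\mc Q_c(\omega)=|1_c\Pi\omega|^2+|1_cE^*\omega|^2+|1_c(1-\Pi-EE^*)\omega|^2
\]
sum to $|\omega|^2$. Consider their entries $\mc Q_c(x,y)$ between sites of level $k$. Discard those with $|x-y|>r'/20$, move those with $\operatorname{dist}(x,c)>r'/20$ to the cell containing $x$, and insert the transport from $y$ to $x$. The first two operations change each form by $O(g^\infty)$. Since $\sum_c\mc Q_c(x,y)=\delta_{xy}$, the resulting forms satisfy $\sum_c\mc Q_c^U(\omega)=|\omega|^2$ exactly, for every $U$.

Let $\Phi^\flat$ be $\Phi$ set to zero at the holes, and $\Phi^\sharp=\Phi-\Phi^\flat$. Divide the cost $h(\phi_x)$ of each hole equally among the cells within distance $r'/4$, and let $N_c$ be the total received by $c$. Then
\[
\sum_xh(\phi_x)=\sum_c\big[\tfrac12\mc Q^U_c(\Phi^\flat)+N_c\big].
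\]
Next, express
\[
z^2\bp(D_k+\mu\dot D_k)^U\psi+\sum_j|\psi_{j+1}-q_{U_j}\psi_j|^2-\bar\eta\eta-\bp'(D_{k'}+\mu'\dot D_{k'})^V\psi'
\]
in the variables $(\eta,\psi')$, and let $\mc F_c$ consist of the terms whose barred variable is in $c$.

Finally, let $\ms d_c$ be kernels on $c^+\times c^+$ that are translates of each other, have entries at most $g^2\Lambda^7$, and sum to zero. With transports inserted they still sum to zero. Let $\mc N$ be a constant with $|\mc N/\mc N_0-1|\le g^2\Lambda^8$, and define
\[
\mc R_c=\frac{\mc N}{P_c}\exp\Big(-\frac\alpha2\mc Q_c^U(\Phi^\flat)-\alpha N_c+\alpha'\sum_{y\in c}h'(\phi'_y)-\mc F_c+\bp'\ms d_c\psi'\Big).
\]
By construction, $\rho'$ has the form \eqref{eq:rep} with
\begin{equation}\label{eq:Xi}
\Xi'=\E\Big[\Xi(U,z\psi)\prod_c\mc R_c\Big].
\end{equation}

Let $n_c$ be the number of holes within distance $r'/4$ of $c$. Let $\mc G_c$ be the event that the seeds of all tiles within distance $r'/2$ of $c$ select the Gaussian alternative, with $|\zeta_t|^2\le L/3$. Its probability is $1-O(g^\infty)$. When $c$ is small for $V$, write $V=e^{gb}$ in the axial gauge on $c^+$, extend $b$ and $\psi'$ by zero, and put $\omega=\M_{k'}db$.

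\begin{lemma}\label{lem:stab}
For all fields, $\|\mc R_c\|\le\exp(g^{0.9}-pn_c)$. If $c$ is small for $V$, then on $\mc G_c$ we have $\phi\le p/r$ within distance $r'/3$ of $c$, and
\[
\log\mc R_c=gp_3+g^2p_4+\mc P_c+O(g^{2.9}).
\]
Here $p_3,p_4$ are polynomials in $(b,\zeta,\psi',\eta)$ of degree at most $3$ and $4$ with coefficients $O(\lambda)$, $p_3$ is odd in $(b,\zeta)$, and
\begin{equation}\label{eq:P}
\begin{split}
\mc P_c={}&\log(\mc N/\mc N_0)+\tfrac12(\beta'-\beta)g^2|1_c\omega|^2+\bp'\ms d_c\psi'\\
&-\big[\bp\big((z^2-1)D_k+\mu\dot D_k\big)\psi-\mu'\bp'\dot D_{k'}\psi'\big]_c .
\end{split}
\end{equation}
The quark terms in \eqref{eq:P} are evaluated at $U=1$, and the bracket is localized as $\mc F_c$ is.
\end{lemma}

\begin{proof}
Suppose first that $n_c=0$. By \eqref{eq:Fphi} we may linearize. Then $\|\mc F_c\|=O(g\Lambda^C)$, and \eqref{eq:dec} gives
\[
\mc Q_c^U(\Phi)=\sum_{y\in c}\phi_y'^2+|1_c\zeta|^2+O(g\Lambda^C).
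\]
All $\zeta_t$ and $s_t$ in $c$ are $O(\lambda)$, so $P_c\ge(1-g)\mc N_0e^{-\alpha|1_c\zeta|^2/2}$. Since $h'(t)\le t^2/2$, the bound follows.

Now suppose that $n_c\ge1$, and let $\Sigma\ge pn_c$ be the sum of $\phi$ over these holes. Then $\alpha N_c\ge p\Sigma/100$. The factors $\mc N$ and $P_c^{-1}$ and the quark terms contribute at most $L^Cw^2\ll p$ to the exponent. So it suffices to show that
\begin{equation}\label{eq:goal}
\alpha'\sum_{y\in c}h'(\phi'_y)-\frac\alpha2\mc Q_c^U(\Phi^\flat)\le o(p\Sigma).
\end{equation}
If $\Sigma\le\Lambda$ we may again linearize, and $\phi'_y=|1_y\Pi\Phi^\flat+1_y\Pi\Phi^\sharp|+O(g\Lambda^C)$, with $\Phi$ restricted to distance $r'/6$ from $c$. The function $h'$ is $p$-Lipschitz and $\mc Q_c(\Phi^\flat)\ge|1_c\Pi\Phi^\flat|^2$. By \eqref{eq:Pi}, the left side of \eqref{eq:goal} is at most
\[
1+Cp\sum_{y\in c}|1_y\Pi\Phi^\sharp|\le1+r^CL^{-1}p\Sigma.
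\]
If $\Sigma>\Lambda$, then $|\mc Q_c^U(\Phi^\flat)|\le\lambda=o(\Sigma)$. Iterating Lemma \ref{lem:block}(iii) and using \eqref{eq:Fphi} on both levels gives $\sum_{y\in c}\phi'_y\le r^CL^{-1/2}(\Sigma+\lambda)$. Since $h'(t)\le pt$, \eqref{eq:goal} follows.

Finally let $c$ be small and let $\mc G_c$ hold. By induction over levels and colors, the shifts $s_t$ within distance $0.4r'$ of $c$ are $O(\lambda)$, so $U$ is there an analytic function of $(gb,g\zeta)$. By \eqref{eq:dec} and \eqref{eq:sob}, $\phi_x\le r^CL^{-1}p+L^3\le p/r$. The Haar alternative changes $P_c$ by a relative amount $O(g^\infty)$, and the Jacobian of the exponential map at $X$ is $1+O(|X|^2)$. Now expand in $g$. The terms of order zero cancel by \eqref{eq:dec} and \eqref{eq:decf}, except for $\mc P_c$.
\end{proof}

We also need to know how $\|K(X)\|$ changes when $z\psi$ is expressed through $(\eta,\psi')$. If no hole lies within distance $r'/5$ of $x$, linearization and \eqref{eq:H} give
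\[
\|z\psi(x,v)\|\le CL^{-3/2}w+L^C\le w.
\]
In any case the norm is at most $L^Cw$. There are at most $L^5$ independent generators within distance $1$ of a cell $c$. So, if $X^+$ is within distance $1$ of a set $Y$ of cells, the substitution multiplies $\|K(X)\|$ by at most
\begin{equation}\label{eq:subst}
\prod_{c\in Y}e^{pn_c/2}.
\end{equation}

\subsection{The new activities}\label{sec:newK}
In each term of $\Xi$, split the activity of every two-cell component as $K(\Delta)K(\Delta')+u_{\Delta\Delta'}$. Regard the first term as two one-cell \emph{pieces} and the second as one piece. Every other component is one piece.

For a piece $X$ with $|X|<40$, let $\pi X$ be the cell of level $k'$ that contains its lexicographically first cell. For a larger piece, let $\pi X$ be the set of cells that meet it. In the latter case, cutting a tour of a spanning tree into arcs of $L/(4\ell)$ steps shows that $|\pi X|\le16(1+8\ell|X|/L)$. Thus $|\pi X|\le|X|/2$ whenever $|X|\ge2$. By (R1), every piece has norm at most
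\begin{equation}\label{eq:piece}
g^{0.94|\pi X|}\,g^{0.01|X|-\nu(X)}.
\end{equation}
Let $K^\pi(Y)$ be the sum of the terms whose pieces have images with union $Y$, and put
\[
K'(Y)=\E\sum_{Y_0\subseteq Y}K^\pi(Y_0)\prod_{c\in Y_0}\mc R_c\prod_{c\in Y\setminus Y_0}(\mc R_c-1).
\]
Then $\Xi'=\sum_YK'(Y)$ by \eqref{eq:Xi}. The integrand depends only on variables and seeds in $Y^+$. So $K'$ is local and multiplicative, and it has the other structural properties in Definition \ref{def:reg}.

Sum \eqref{eq:piece} over all terms. A small cell near $c$ contributes a factor $1+2g^{0.01}$, and there are at most $CL^4$ of these. Any other cell contributes at most $1+g^{-1}$, and there are at most $Cn_c$ of these. With \eqref{eq:subst} and Lemma \ref{lem:stab}, this gives
\begin{equation}\label{eq:point}
\Big\|K^\pi(Y_0)\prod_{c\in Y_0}\mc R_c\Big\|\le(2g^{0.94})^{|Y_0|}.
\end{equation}
Hence $\|K'(Y)\|\le\E\prod_{c\in Y}(\|\mc R_c-1\|+2g^{0.94})$. Each factor is at most $3$. If $c$ is small, its factor is at most $3g^{0.94}$ on $\mc G_c$. The cells can be split into $5^4$ classes within which the factors are independent. H\"older's inequality therefore gives
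\begin{equation}\label{eq:crude}
\|K'(Y)\|\le(4g^{0.94})^{|Y|-\nu'(Y)}\,3^{\nu'(Y)} .
\end{equation}
This proves (R1), with a factor $o(1)$ to spare, unless $Y$ is a single small cell. That case will follow from (R2).

\subsection{The contraction estimate}
For an invariant function $u$ of the fields on $\Delta^+$, with translates $u_\Delta$, define
\[
\mc Lu(b,\psi')=\sum_{\Delta\subset c}\E\,u_\Delta(F^*+Q^kE\zeta,\ \psi^*+\ms G\eta),\qquad F^*=Q^k\omega,\quad\psi^*=\HH\psi',\quad\bp^*=\bp'\bH .
\]
Here $\zeta,\eta$ have their exact Gaussian laws. The map $\mc L$ does not raise degrees and preserves parity. For a quadratic form $\ms q$ on constant $2$-forms, write $\ms q[\omega]=\sum_x\ms q(\omega(x))$.

\begin{lemma}\label{lem:contr}
There are an invariant quadratic form $\ms q$ and kernels $\ms B_\Delta$ on $\Delta^+\times\Delta^+$, which are translates of each other, such that $|\ms q|+w^2\|\ms B_\Delta\|\le r^C\trn u$ and
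\[
\trn{\mc Lu-\mathrm{const}-\ms q[1_c\omega]-\textstyle\sum_{\Delta\subset c}\bp^*\ms B_\Delta\psi^*}\le r^CL^{-1}\trn u .
\]
The three subtracted terms are linear in $u$, and they vanish if $u$ is odd in $f$.
\end{lemma}

\begin{proof}
Let $\trn u=1$. Under $\E_k$, the covariance of $f$ on $\Delta^+$ lies between $r^{-C}$ and $C$. For the lower bound, note that $\omega\mapsto(Q^k\omega)|_{\Delta^+}$, defined on exact forms, has the right inverse $f\mapsto\M_kdA$, where $A$ is the axial potential of $f$ extended by zero. The quark covariance has bounded entries. On $\Delta^+$, the covariances of the fluctuations $Q^kE\zeta$ and $\ms G\eta$ differ from these by the covariances of $F^*$ and $\psi^*$ under $\E_{k'}$. By \eqref{eq:sob} and \eqref{eq:H}, the differences are $O(r^CL^{-2})$.

Let $T(f,\psi)$ be the convolution of $u$ with the free law, and $T_\Delta$ its convolution with the law of the fluctuations. Measure both with weight $w/2$. Differentiating the Gaussian density and using Gram's inequality bounds their first three derivatives in $f$ by $r^C(1+|f|)^4$. For $T_\Delta-T$ the same bounds hold with an extra factor $L^{-2}$. This follows by differentiating in the covariance, with Cauchy's estimate for the quark covariance.

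Put $f_\Delta=F^*|_{\Delta^+}$ and $a=1+|db|$. By \eqref{eq:sob} and H\"older's inequality,
\[
\sum_{\Delta\subset c}|f_\Delta|^i\le r^CL^{4-2i}a^i,\qquad0\le i\le4 .
\]
By \eqref{eq:H}, substituting $\psi^*$ multiplies the part of Grassmann degree $i$ by at most $(CL^{-3/2})^i$. We now estimate $\mc Lu=\sum_\Delta T_\Delta(f_\Delta,\psi^*)$ degree by degree.

The terms of Grassmann degree at least $4$ contribute at most $r^CL^{-2}a^4$. In degree $2$, replacing $T_\Delta(f_\Delta,\cdot)$ by $T(0,\cdot)$ costs $r^CL^{-1}a^4$, and this defines $\ms B_\Delta$.

In degree $0$, expand $T_\Delta$ in $f$. The linear term vanishes because $\lalg$ has no invariant vector. The terms beyond second order contribute
\[
r^C\sum_\Delta(|f_\Delta|^3+|f_\Delta|^4)\le r^CL^{-2}a^4.
\]
In the quadratic term, replace $T_\Delta$ by $T$, and $f_\Delta$ by the constant form $F^*(x)$, averaging over $x\in\Delta$. By \eqref{eq:sob} this costs $r^CL^{-1}a^2$. What remains is $\sum_{x\in c}\ms q(F^*(x))$ for some $\ms q$. By \eqref{eq:sob} again, it is $\ms q[1_c\omega]$ up to the same error.
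\end{proof}

\subsection{Expansion to second order}\label{sec:second}
Let $Y$ be one small cell, or two cells as in (R3). By \eqref{eq:point}, we may condition on $\bigcap_{c\in Y}\mc G_c$ at a cost $O(g^\infty)$. Terms of $K^\pi$ with three or more cells then sum to $O(g^{2.7}\lambda)$. Because of the way we split two-cell components,
\[
\sum_{Y_0\subseteq Y}K'(Y_0)=\E\exp\Big(\sum_{c\in Y}v_c\Big)+O(g^{2.6}),\qquad v_c=\log\mc R_c+\sum_{\Delta\subset c}u_\Delta+\sum_{\pi\{\Delta,\Delta'\}=c}u_{\Delta\Delta'} .
\]
Therefore
\[
u'_c=\E v_c+\tfrac12\operatorname{Var}v_c+O(g^{2.6}),\qquad u'_{cc'}=\operatorname{Cov}(v_c,v_{c'})+O(g^{2.6}).
\]
Up to $O(g^2\Lambda^9)$, $v_c$ is a polynomial of degree at most $3$ and size $g\Lambda\lambda$. The Gaussian covariance of two such polynomials has degree at most $4$ and size $g^2\Lambda^2\lambda$. This proves (R3) and takes care of the variance.

It remains to compute $\E\sum_\Delta u_\Delta$. The arguments of $u_\Delta$ are those in the definition of $\mc L$, plus quadratic terms of size $g\lambda$, plus $O(g^2\Lambda^8)$. For $u^{\rm I}$, these corrections produce a polynomial of degree at most $4$ and size $g^2\Lambda\lambda$, plus $O(g^{2.6})$. For $u^{\rm II}$ they produce $O(g^{2.6})$.

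The function $u^{\rm III}$ need not be smooth in $f$. However, the linear map $\zeta\mapsto f|_{\Delta^+}$ has a right inverse of norm $r^C$, by the covariance bound in the last proof. So the correction to $f$ can be absorbed in a change of the variable $\zeta$ that is $g\lambda$-close to the identity in $C^1$. This changes the law of $\zeta$ by $O(g\lambda)$ in total variation. The Grassmann degree is at most $Cr^4$, so the correction to $\psi$ also has relative effect $O(g\lambda)$. Hence $\E\sum_\Delta u_\Delta^{\rm III}=\mc Lu^{\rm III}+O(g^3)$.

Apply Lemma \ref{lem:contr} to each of the three parts of $u$. With $\varepsilon=L^{-2/5}g^2\Lambda^4$, we obtain
\begin{equation}\label{eq:u'}
\begin{gathered}
u'_c=\mathrm{const}+\E\mc P_c+\ms q[1_c\omega]+\sum_{\Delta\subset c}\bp^*\ms B_\Delta\psi^*+\tilde u^{\rm I}+\tilde u^{\rm II}+\tilde u^{\rm III},\\
\trn{\tilde u^{\rm I}}=o(g\Lambda),\qquad\trn{\tilde u^{\rm II}}\le\varepsilon,\qquad\trn{\tilde u^{\rm III}}=o(g^{9/4}).
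\end{gathered}
\end{equation}
The last three terms have the form required in (R2), and $|\ms q|+w^2\|\ms B_\Delta\|\le r^Cg^2\Lambda^4$.

\subsection{Choice of the parameters}\label{sec:choice}
The cells and colors break the symmetries, but $\rho'$ has them. We use this to identify the remaining terms of \eqref{eq:u'}. For the moment take $\beta'=\beta$, $\mu'=L\mu$, $z=1$ and $\ms d_c=0$. The estimates below hold uniformly near the fields at which we evaluate them, so null sets do not matter.

Take an Abelian field $V$ of constant curvature $gf\otimes\ms e$ on a large torus, where $|f|\le1$ and $\ms e\in\lalg$ is a unit vector generating a circle. A dense set of $f$ occurs in this way. We use the standard convergence theorem for the cluster expansion \cite{KP}: if scalar activities satisfy $|K'(Y)|\le\delta_0^{|Y|}$ with $\delta_0$ small, then $\log\sum_YK'(Y)$ is the sum of its cluster series, and the clusters of total size at least three contribute $O(\delta_0^3)$ per cell.

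By (R3) and \eqref{eq:u'}, the logarithm of the scalar part of $\rho'(V)$, per cell and averaged over $\pm f$, is therefore
\[
\mathrm{const}+r'^4\big(\ms q(f\otimes\ms e)-\tfrac\alpha2|f|^2\big)+O(r^C\varepsilon).
\]
By the symmetries, its dependence on $f$ is real and invariant under the hypercubic group. Every quadratic form on $\lalg$-valued constant $2$-forms that is invariant under $G$ and the hypercubic group is a multiple of $|\cdot|^2$. Hence $\ms q=a_0|\cdot|^2+O(r^C\varepsilon)$ with $a_0$ real.

Next put $\ms B=\sum_\Delta\ms B_\Delta$. This kernel has period $r$ and range $3r$ on level $k$. Each of its diagonals is a constant plus the Laplacian of a periodic function bounded by $r^C\|\ms B\|$. The symbol of the constant part has the form
\[
\Gamma_0\dot D_k(\theta)+i\sum_\nu\Gamma_\nu\sin\theta_\nu+O(r^C\|\ms B\||\theta|^2).
\]
Summing by parts twice and using \eqref{eq:H}, we find
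\[
\bH\ms B\HH=\bH\Big(\Gamma_0\dot D_k+\sum_\nu\Gamma_\nu\nabla_\nu\Big)\HH+O(r^CL^{-1/2}\|\ms B\|),
\]
where $\nabla_\nu$ is the symmetric difference. On the smallest torus and at $V=1$, the bilinear part of $\log\rho'$ has kernel
\[
-D_{k'}-L\mu\dot D_{k'}+\bH\ms B\HH+O(r^C\varepsilon/w^2).
\]
This kernel has the symmetries, and they commute with $\HH$ and $\bH$. So we may average the matrices $\Gamma_0,\Gamma_\nu$ over them. By Schur's lemma the averages act as scalars on color and flavor. The hypercubic group forces $\Gamma_0=a_1$ and $\Gamma_\nu=a_2\gamma_\nu$, and the antilinear symmetry makes $a_1,a_2$ real. Since $\gamma\cdot\nabla-D_k$ has symbol $O(|\theta|^2)$,
\[
\bH\ms B\HH=La_1\dot D_{k'}+a_2\bH D_k\HH+O(r^C\varepsilon/w^2).
\]

The quantities $\ms q$ and $\ms B$ depend only on $\rho$. We now make the final choice
\[
\beta'=\beta-2a_0g^{-2},\qquad\mu'=L(\mu-a_1),\qquad z^2=1+a_2 .
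\]
By \eqref{eq:P}, the terms in $\omega$ in \eqref{eq:u'} cancel up to $O(r^C\varepsilon)$. The displayed bilinear terms, apart from $\ms d_c$, form kernels $\ms B'_c$ on $c^+\times c^+$ whose sum over $c$ is $O(r^C\varepsilon/w^2)$. Divide each entry of this sum equally among the cells $c$ for which both of its sites are in $c^+$. Let $\ms d_c$ be the share of $c$ minus $\ms B_c'$. Choose $\mc N$ to cancel the constant.

All these choices are within the allowed ranges, and $r^C\varepsilon=o(g^2\Lambda^4)$. This proves (R2). The thresholds depend only on $g$ and $g'$, so the continuity assertion follows from dominated convergence. Proposition \ref{prop:step} is proved. \qed

\section{The running coupling}\label{sec:flow}

Proposition \ref{prop:step} only gives $|\beta'-\beta|\le3\Lambda^5$. We now correct $\beta$ so that the large part of this increment telescopes.

\begin{prop}\label{prop:flow}
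To a regular density with $\frac14\le\alpha\le4$ one can assign $\hat\beta=\beta+O(\Lambda^C)$, depending continuously on $\beta$ and the polynomials in {\rm(R2), (R3)}, such that in Proposition \ref{prop:step}
\[
\hat\beta'=\hat\beta-\bb\log L+O(1).
\]
\end{prop}

\subsection{Smooth actions}
Add the polynomial parts of all $u_\Delta$ and $u_{\Delta\Delta'}$ to $-\frac\alpha2\sum|\Phi_x|^2-\bp D_k^U\psi$. Omit the polynomial terms that do not involve $f$, and write the result as
\[
-\beta S(U)-\Gamma(U)-\bp\mc D(U)\psi,
\]
where $\Gamma$ collects the scalar quadratic terms of the polynomials. Average $S,\Gamma,\mc D$ over the symmetries. They are then gauge invariant sums of local terms of range $Cr$, analytic near flat fields, whose derivatives of each fixed order in $\log U$ are at most $\Lambda^C$.

Suppose that the torus has side at most $\Lambda^C$, that $|\mu|\le g^2\Lambda^7$, and that $U=e^{gA}$ with $|A|\le\Lambda^C$ and $|F|\le p/\sqrt r$. Then all cells are small, also after applying a symmetry, and expanding $\log\Xi$ gives
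\begin{equation}\label{eq:smooth}
-\log\rho=\mathrm{const}+\beta S+\Gamma+\bp\mc D\psi+\mc E(\psi)+O(g^{9/4}\Lambda^C).
\end{equation}
Here $\mc E$ does not depend on $A$, and $\|\mc E\|\le g^2\Lambda^C$.

\subsection{A constant background}
Fix a unit vector $\ms e\in\lalg$, and let $U_t=\exp(tx_1\ms e\,dx_2)$. This is a critical point of $S$. Indeed, the gradient there commutes with $\ms e$ and is translation invariant, and the symmetry $x\mapsto-x$ reverses its sign. Let $H_t$ be the Hessian of $S$ at $U_t$, let $d_t$ be the covariant gradient, and let $\mc D_t=\mc D(U_t)$. Gauge invariance gives $H_td_t=0$.

Let $\tau_n$ be the trace per site on fields that are antiperiodic in $x_3$ with period $n$, and let $\gamma(t)$ be the value of $\Gamma(U_t)$ per site. Define
\begin{gather*}
\mc W_n(t)=\tfrac12\tau_n\log(H_t+d_td_t^*)-\tau_n\log d_t^*d_t-\tfrac12\tau_n\log\mc D_t^*\mc D_t,\\
\beta(n)=\beta+\gamma''(0)+\mc W_n''(0).
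\end{gather*}
Second derivatives mean twice the coefficient of $t^2$ in the expansion at $t=0$.

\begin{lemma}\label{lem:loop}
For a sufficiently large constant $C_0$ and all $n,n'\in[\Lambda^{C_0}/2,\Lambda^{C_0+1}]$, we have $|\beta(n)-\beta|\le\Lambda^{C_0}$ and $\beta(n')-\beta(n)=-\bb\log(n'/n)+O(1)$.
\end{lemma}

\begin{proof}
After removing the straight line transport, each operator has a translation invariant kernel that commutes with $\ms e$, and hence a symbol. Composition of operators becomes the Moyal product of symbols,
\[
a\star a'=\sum_{i\ge0}t^i\{a,a'\}_i,\qquad \{a,a'\}_i=\frac{(\pm\ms e/2)^i}{i!}(\partial_1\partial_2'-\partial_2\partial_1')^i\,a(\theta)a'(\theta')\Big|_{\theta'=\theta}.
\]
The trace $\tau_n$ averages the trace of the symbol over the Brillouin zone, with $\theta_3\in\frac\pi n(2\Z+1)$.

Up to $O(g^\infty)$ we may replace the symbol of $\mc D_0$ by $D_k(\theta)$. Also $H_0=d^*\Sigma_0d$, where $\Sigma_0\ge\frac12$. By symmetry and Lemma \ref{lem:M}, $\Sigma_0(0)$ is a scalar equal to $1+O(g^\infty)$. Dividing $H_t$ by this scalar changes $\mc W_n$ by a constant, so we may assume that it is $1$.

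Each of the three operators in $\mc W_n$ now has a symbol $\mc K_0+t\mc K_1+t^2\mc K_2+\cdots$, with derivatives bounded by $\Lambda^C$, and
\[
\mc K_0\ge c|\theta|^2,\qquad\mc K_0=|\theta|^2+O(\Lambda^C|\theta|^3).
\]
Moreover $\mc K_1(0)$ is the same as for the corresponding operator on $\R^4$. For the last two operators this follows from the product formula and the linear terms of $d_0$ and $D_k$. For the first, the terms of order $t\theta$ in $H_t\star d_t=0$ determine the coefficient of $t$ in $H_t(0)$, and the continuum Hessian satisfies the same equation.

For $s\ge0$, the symbol of the resolvent is $\mc J_0+t\mc J_1+t^2\mc J_2+\cdots$, where
\begin{gather*}
\mc J_0=(\mc K_0+s)^{-1},\qquad\mc J_1=-\mc J_0(\mc K_1\mc J_0+\{\mc K_0,\mc J_0\}_1),\\
\mc J_2=-\mc J_0(\mc K_1\mc J_1+\mc K_2\mc J_0+\{\mc K_0,\mc J_1\}_1+\{\mc K_1,\mc J_0\}_1+\{\mc K_0,\mc J_0\}_2).
\end{gather*}
Since $|\theta_3|\ge\pi/n$, a Neumann series in the algebra of summable kernels justifies this for small $t$, and shows that the operators are strictly positive. The coefficient of $t^2$ in $\tau_n\log$ is $-\int_0^\infty\tau_n\mc J_2\,ds$.

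For $s\le1$, $\mc J_2$ differs from its continuum version by $O(\Lambda^C(|\theta|^2+s)^{-5/2})$. For $s\ge1$ both are $O(\Lambda^Cs^{-2})$. A derivative in $\theta$ costs one more power of $(|\theta|^2+s)^{-1/2}$ when $s\le1$. Hence $\mc W_n''(0)$ is the average of $\Omega_0+\Omega_1$, where $\Omega_0$ is the continuum expression, homogeneous of degree $-4$, and
\[
|\Omega_1|+|\theta||\nabla\Omega_1|\le\Lambda^C|\theta|^{-3}.
\]
The average of $\Omega_1$ is a Riemann sum in $\theta_3$. It equals a number of size $\Lambda^C$ that does not depend on $n$, up to $O(\Lambda^Cn^{-1}\log n)$.

To evaluate the continuum term, take a weight space on which $t\ms e$ acts as $i\chi$. At fixed $\theta_3$, the heat trace of the covariant Laplacian per unit volume is
\[
e^{-s\theta_3^2}(4\pi s)^{-3/2}\frac{s\chi}{\sinh s\chi}.
\]
The vector operator is this Laplacian shifted by $2\chi,-2\chi,0,0$, and the unshifted components cancel the scalar term. The squared Dirac operator has shifts $\chi,\chi,-\chi,-\chi$. Now
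\[
2\cosh(2s\chi)\frac{s\chi}{\sinh s\chi}=2+\tfrac{11}3s^2\chi^2+\cdots,\qquad4\cosh(s\chi)\frac{s\chi}{\sinh s\chi}=4+\tfrac43s^2\chi^2+\cdots .
\]
The sums of $\chi^2$ over the weights are $c_Gt^2$ and $N_fc_Rt^2$. Therefore
\[
\int_{\R^3}\Omega_0\frac{d\theta_1d\theta_2d\theta_4}{(2\pi)^3}=-\frac{11c_G-4N_fc_R}3\int_0^\infty\frac{s\,e^{-s\theta_3^2}}{(4\pi s)^{3/2}}\,ds=-\frac{\pi\bb}{|\theta_3|}.
\]
Restricting the integral to $[-\pi,\pi]^3$ changes it by $O(1)$. The average over $\theta_3$ is then $-\bb\log n+O(1)$, which proves the lemma.
\end{proof}

\subsection{Invariance under blocking}

\begin{lemma}\label{lem:inv}
In Proposition \ref{prop:step}, $\beta'(n)=\beta(Ln)+o(1)$ for $n=\lceil\Lambda^{C_0}\rceil$.
\end{lemma}

\begin{proof}
For $V$ near $1$, let $U^*(V)$ minimize $S$ over the variables $\xi$ near $1$, and let $\mc H$ be the Hessian in $\xi$ there. Consider the form $\bp\mc D\psi+\sum_j|\psi_{j+1}-q_{U_j}\psi_j|^2$ at $U^*(V)$. Let $\mc A$ be its block in the variables $\psi_j$ with $j<k'$, and let $\tilde{\mc D}(V)$ be the Schur complement. Put
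\[
\tilde S=S(U^*),\qquad\tilde\Gamma=\Gamma(U^*)+\tfrac12\log\det\mc H-\tfrac12\log\det\mc A^*\mc A .
\]
At $V=1$, the operators $\mc H$ and $\mc A$ have bounded range on level $k'$. By Section \ref{sec:coord}, they and their inverses have norm at most $\lambda$. Thus the Taylor coefficients of $\tilde S,\tilde\Gamma,\tilde{\mc D}$ of each fixed order decay exponentially at rate $1/\lambda$. On tori of side at least $\Lambda$, they equal their infinite volume versions up to $O(g^\infty)$. Writing $\log\det=\Tr\log$ exhibits $\tilde\Gamma$ as a sum of gauge invariant terms with this decay.

Take a torus of side about $\Lambda^{C_1}$ on level $k'$, with $C_1$ large, and let $V=e^{gb}$ with $\|b\|_\infty\le1$. By \eqref{eq:point} and Lemma \ref{lem:stab}, the integrand in \eqref{eq:Xi} has norm at most $2$, and it is $1+o(1)$ on $\bigcap_c\mc G_c$. So we may restrict the integral to this event, where \eqref{eq:smooth} applies.

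Integrate out the quarks and apply Laplace's method to the $\Lambda^C$ variables $\xi$. The correction of order $g^2$, and the contributions of $\mc E$ and $z-1$, are independent of $b$ up to $O(g^3\Lambda^C)$. Compare the result with \eqref{eq:smooth} for $\rho'$. Up to terms that do not depend on $b$, we get
\[
\beta'S'+\Gamma'=\beta\tilde S+\tilde\Gamma+O(g^{2.2}),\qquad\mc D'=\tilde{\mc D}+O(g^{2.2}).
\]
To this accuracy both sides are polynomials in $b$ of degree at most $4$, so we may compare homogeneous parts. By \eqref{eq:dec} and \eqref{eq:decf}, the quadratic parts of $S',\tilde S$ agree up to $O(g^\infty)$, and so do $\mc D'(1),\tilde{\mc D}(1)$. It follows that, in the variable $\log V$, the Taylor coefficients of $S',\tilde S$ through order $4$ and of $\mc D',\tilde{\mc D}$ through order $2$ agree up to $O(g^{0.1})$.

Let $\mc W^{\rm new}_n$ and $\tilde{\mc W}_n$ be formed from $(S',\mc D')$ and $(\tilde S,\tilde{\mc D})$. The formula for $\mc J_2$ shows that their second derivatives at $0$ differ by $o(1)$.

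The quadratic parts give $(\beta'-\beta)S'_2+\Gamma'_2=\tilde\Gamma_2+O(g^{0.1})$. Each of these is a quadratic form in $db$, with kernel bounded by $\Lambda^C$ and decaying at rate $1/\lambda$. Test them on $b=\theta^{-1}\sin(\theta x_1)\ms e\,dx_2$, where $\theta$ is the lowest frequency of the torus. The value per site is half the value on $x_1\ms e\,dx_2$, up to $O(\Lambda^C\theta)$, with $C$ independent of $C_1$. Taking $C_1$ large, and writing $\gamma_{\rm new},\tilde\gamma$ for the values of $\Gamma',\tilde\Gamma$ per site, we get $\beta'+\gamma_{\rm new}''(0)=\beta+\tilde\gamma''(0)+o(1)$. Thus
\begin{equation}\label{eq:tilde}
\beta'(n)=\beta+\tilde\gamma''(0)+\tilde{\mc W}_n''(0)+o(1).
\end{equation}

By Lemma \ref{lem:block}(ii), the block field of $U_{t/L^2}$ is $U_t$, up to gauge. Since $U_{t/L^2}$ is a critical point, it is $U^*(U_t)$. On a finite torus, the Gaussian integral of $H_t$ over $1$-forms modulo the range of $d_t$ is a constant times
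\[
\det(d_t^*d_t)\det(H_t+d_td_t^*)^{-1/2}.
\]
Evaluate it in the coordinates of Lemma \ref{lem:block}(i), whose linearization has determinant of modulus one. The gauge parameters away from level $k'$ eliminate the tree edges with unit Jacobian. Integrating over $\xi$ then gives $(\det\mc H)^{-1/2}$ times the corresponding integral for $\tilde S$. Likewise $\det\mc D=\det\mc A\det\tilde{\mc D}$.

Use antiperiodic fields, and let the other three sides tend to infinity, for a dense set of small $t$. This gives
\[
L^4\mc W_{Ln}(t/L^2)=\tilde{\mc W}_n(t)+\tfrac12\tau_n\log\mc H-\tfrac12\tau_n\log\mc A^*\mc A+\mathrm{const}.
\]
In the Taylor coefficients of the last two traces we may replace $n$ by $\infty$, at a cost $O(g^\infty)$. Hence $\gamma''(0)+\mc W_{Ln}''(0)=\tilde\gamma''(0)+\tilde{\mc W}_n''(0)+o(1)$. Together with \eqref{eq:tilde}, this proves the lemma.
\end{proof}

Proposition \ref{prop:flow} follows from Lemmas \ref{lem:loop} and \ref{lem:inv}, with $\hat\beta=\beta(\lceil\Lambda^{C_0}\rceil)$.

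\section{Completing the proof}\label{sec:end}

\subsection{Tuning the bare parameters}
Fix $g_0$ sufficiently small. Define $g_i$ and $L_i$ by \eqref{eq:scheme} with $g=g_i$ and $g'=g_{i-1}$. Put $\epsilon_0=(\ell^2r_0)^{-1}$ and $\epsilon_i=\epsilon_{i-1}/L_i$. Then $g_i^{-2}\sim\bb\log(1/\epsilon_i)$, and $1/\epsilon_i$ is a multiple of $\ell^2r_i$.

Start from Wilson's density at mesh $\epsilon_I$, with $(\beta,m)$ in the closure of
\[
O_{I+1}=\{\tfrac13<g_I^2\beta<3,\ |m|<g_I^2\Lambda_I^6\}.
\]
Apply Proposition \ref{prop:step} repeatedly. At mesh $\epsilon_i$, put
\[
y_i=\big(2(g_i^2\hat\beta_i-1),\ \mu_i/(g_i^2\Lambda_i^6)\big).
\]
The next step can be taken whenever $y_i\in[-1,1]^2$. If a coordinate of $y_i$ equals $\pm1$, then the same coordinate of $y_{i-1}$ has the same sign and modulus greater than $1$. For the mass this follows from Proposition \ref{prop:step}. For the coupling, $\hat\beta_i-g_i^{-2}$ changes by $O(1)$ by Proposition \ref{prop:flow}, while $g_i^{-2}/2$ decreases by $\frac12\bb\log L_i$.

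Let $O_i$ be the part of $O_{i+1}$ where $y_i\in(-1,1)^2$. The map $y_I$ has Brouwer degree one at $0$ on $O_{I+1}$, and maps the boundary outside the open square. Suppose that the same is true of $y_i$ on $O_{i+1}$. By excision $y_i$ has degree one on $O_i$, and it maps $\partial O_i$ to the boundary of the square. By the previous paragraph, the segment from $y_i$ to $y_{i-1}$ avoids the open square on $\partial O_i$. So the same is true of $y_{i-1}$ on $O_i$.

By induction there are bare parameters $(\beta^{(I)},m^{(I)})$ for which all steps can be taken and $y_0=0$. For these, $|\hat\beta_i-g_i^{-2}|\le Ci=o(g_i^{-2})$. Hence
\begin{equation}\label{eq:alpha}
\alpha_i\to1\quad\text{as }i\to\infty,\text{ uniformly in }I\ge i .
\end{equation}
The numbers $z_j^{(I)}$ are those given by Proposition \ref{prop:step} at the first level of each step, and $1$ at the other levels. None of these choices depends on the torus.

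\subsection{The partition function}
Consider a torus with integer sides $M_1,\dots,M_4$. Let $\hat Z$ be the modulus of the integral of \eqref{eq:rep} at mesh $\epsilon_0$, without the factor $\mc C^{\#\text{cells}}$. By (R1), $\hat Z$ is bounded above uniformly in $I$. We claim that it is also bounded below.

First let all $M_\nu\le2$, so that the number of cells is bounded. The quark integral has constant phase as a function of the gauge field, because the original one is nonnegative. So we may restrict to $|U_e|\le g_0^3$. There the antiperiodic Dirac operator has an inverse of norm at most $Cr_0\le w_0^2$, by Lemma \ref{lem:D}, and $\|\Xi-1\|\le\frac12$. By Gram's inequality, the quark integral has modulus at least half that of the determinant. This gives a lower bound independent of $I$.

For larger tori we use L\"uscher's theorem \cite{Lu}. For $m>-1$ and antiperiodic quarks, the partition function is $\Tr\ms T^n$, where $n$ is the number of sites in a chosen direction and $\ms T$ is a positive operator independent of $n$. The construction of $\ms T$ uses only that the link matrices are unitary. Hence $\log\hat Z$, which differs from the logarithm of the partition function by a multiple of the volume, is convex in each $M_\nu$. As a function of one side,
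\[
\hat Z(M)\ge\hat Z(2)^{M-1}/\hat Z(1)^{M-2}\qquad(M\ge2).
\]
Applying this in each direction in turn proves the claim.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
For fixed $i$, the constants produced by the steps from $\epsilon_i$ to $\epsilon_0$ are bounded above and below in modulus, uniformly in $I$. So (R1) and the lower bound on $\hat Z$ bound the normalized density at mesh $\epsilon_i$. By Lemma \ref{lem:block}(i), $\mc T_z$ is bounded and weak-$*$ continuous on $L^\infty$, and it depends polynomially on $z$. This gives the bounds at the other meshes. A diagonal subsequence, along which the $z_j^{(I)}$ also converge, gives a continuum state.
\end{proof}

\subsection{Observables}
Let $\Delta_0$ be the cell at the origin. An \emph{insertion} is a family of gauge invariant functions $\dot K(X)$ of the fields in $X^+$, indexed by the connected sets $X\ni\Delta_0$. Extend it to all $X\ni\Delta_0$ by multiplying by the activities $K$ of the other components. Its \emph{value} is the integral of \eqref{eq:rep} with $\sum\dot K(X)$ in place of $\Xi$, divided by $\int\rho$. Its \emph{size} is the least $a$ such that
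\[
\|\dot K(X)\|\le a\,g^{-0.96}\,g^{0.9|X|+0.05-\nu(X)}\quad(X\text{ connected}),\qquad\trn{\dot K(\Delta_0)}\le a .
\]
Its \emph{mean} is $\E_k\dot K(\Delta_0)$. In the last two expressions, $\dot K(\Delta_0)$ is set to zero when $\Delta_0$ is not small.

An observable $\mc O$ supported in $\Delta_0$ gives the insertion $\dot K(X)=\mc O\,[K(X)+K(X\setminus\Delta_0)]$. Its value is $\langle\mc O\rangle$, and its size is at most $3\sup\|\mc O\|$.

\begin{lemma}\label{lem:obs}
The value of an insertion of size $a$ on level $k$ equals its mean plus the value of an insertion on level $k'$ that has size at most $a/2$ and mean $O(ag^{1/2})$.
\end{lemma}

\begin{proof}
Repeat Section \ref{sec:newK}, treating the component containing $\Delta_0$ as one piece. Its image contains the cell $c_0$ at the origin. We obtain an insertion $\dot K'$ with the same value, which obeys \eqref{eq:crude} with an extra factor $ag^{-0.96}$. So its size is $o(a)$, except possibly for the term $\dot K'(c_0)$ when $c_0$ is small.

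For that term, argue as for $u^{\rm III}$ in Section \ref{sec:second}. This gives $\dot K'(c_0)=T_{\Delta_0}(f_{\Delta_0},\psi^*)+O(ag^{0.8})$, in the notation of the proof of Lemma \ref{lem:contr} with $u=\dot K(\Delta_0)$. By the bounds in that proof, this function differs from the mean $T(0,0)$ by at most $r^CL^{-1}a$ in the norm $\trn\cdot$. By Section \ref{sec:coord}, its expectation under $\E_{k'}$ is $T(0,0)+O(ag^{0.8})$.

Now subtract $T(0,0)$ times the insertion of the observable $1$. Since $|T(0,0)|\le r^Ca$, this changes the size of the other terms by $o(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Terms of $\ms O$ with unequal numbers of $\psi$ and $\bp$ have zero expectation on both sides, so we discard them. For large $i$, the observable $\ms O^{\epsilon_i}$ is supported in $\Delta_0$, and its insertion has size $a\le\sigma_i^{C}$, with $C$ depending on $\ms O$ and $\kappa$. Apply Lemma \ref{lem:obs} $i$ times. At mesh $\epsilon_0$, the lower bound on $\hat Z$ shows that the value of an insertion is at most $C_M$ times its size. Therefore, uniformly in $I\ge i$,
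\[
\big|\langle\ms O^{\epsilon_i}\rangle-\E_k\ms O^{\epsilon_i}\big|\le Ca\sum_{j\le i}2^{j-i}g_j^{1/2}+C_Ma2^{-i},\qquad\ell^k=\epsilon_i/\epsilon_I .
\]
The right side tends to zero as $i\to\infty$. Let $I\to\infty$ along the subsequence, so that $k\to\infty$, and then let $i\to\infty$. By \eqref{eq:alpha} and $g_i^{-2}\sim\bb\log(1/\epsilon_i)$, the free expectation tends to $\E_\infty\ms O$.
\end{proof}

\appendix

\section{Proof of the lemma on block averages}

\begin{proof}[Proof of Lemma \ref{lem:block}]
(i) Pass to the gauge in which the tree edges are $1$. The other edges inside blocks form part of $\xi$, and they determine the frames. Given these edges, the $Y_e$ joining two blocks are independent and Haar distributed. Let $e_0$ be the central joining edge, and let the rest of $\xi$ consist of the ratios $Y_eY_{e_0}^{-1}$. Then $VY_{e_0}^{-1}$ is a function of these ratios. The whole change of variables is thus a composition of left and right translations of one variable by functions of the others.

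(ii) Analyticity is clear. To first order, $\log Y$ inside a block is the average of the axial gauge potentials. For the tree based at $y$, the potential on the edge $(x,x+e_\nu)$ is a sum of line sums of the curvature, from $y_{\nu'}$ to $x_{\nu'}$, in directions $\nu'\ne\nu$. Exchanging $x_{\nu'}$ and $y_{\nu'}$ reverses the sign of the corresponding line sum. So the average of $\log Y$ over each cross section of the block vanishes, and $Q\log Y$ is the average over the joining edges, as claimed. For commuting fields every mean is linear.

(iii) Let $\Sigma$ be the sum of $|U_{P'}|$ over the four blocks at the corners of $P$. In an axial gauge, $|Y_e|$ is at most the sum of $|U_{P'}|$ over a ribbon ending at $e$. Suppose that the tree runs through $P'$ along an axis followed by $i$ further axes. Then $P'$ lies on at most $\ell^{i+1}$ ribbons, and only for a fraction $\ell^{-i}$ of the base points. So the sum of $|Y_e|$ inside the blocks, averaged over the trees, is at most $\ell\Sigma$.

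The minimizing frame does at least as well. For the mean frame, $\log Y$ is the average of its values for the trees, up to $O_\ell(\max|U_{P'}|^2)$. Hence for small $\delta$ the sum is at most $2\ell\Sigma$ in both cases.

For neighboring joining edges, $|Y_eY_{e'}^{-1}|$ is bounded by one plaquette and two inner edges. With either definition of $V$,
\[
\sum_e|Y_eV^{-1}|\le2\ell^{-3}\sum_{e,e'}|Y_eY_{e'}^{-1}|\le C\ell\sum_{e\sim e'}|Y_eY_{e'}^{-1}|\le C\ell^2\Sigma .
\]
Compare $V_P$ with the holonomy around a translate of the boundary of $P$ by a uniformly random site of the central block. Each plaquette is enclosed with probability at most $\ell^{-2}$, and each edge is used with probability at most $C\ell^{-3}$. Therefore
\[
|V_P|\le\ell^{-2}\Sigma+C\ell^{-3}(\ell+\ell^2)\Sigma\le C\ell^{-1}\Sigma,
\]
with $C$ an absolute constant. Sum over $P$ and take $\ell$ large.
\end{proof}

\section{Proofs of the lemmas on the free theory}

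Let $n=\ell^k$. A coarse momentum $\theta\in[-\pi,\pi]^4$ corresponds to the fine momenta $\theta^j=(\theta+2\pi j)/n$, $|j|_\infty<n/2$. The average over a block has a multiplier $\hat q_j(\theta)$, a product of Dirichlet kernels. In a complex neighborhood of $[-\pi,\pi]^4$ that does not depend on $n$, we have $|\hat q_0|\ge c$ and $|\hat q_j|\le C\prod_\nu(1+|j_\nu|)^{-1}$. An operator that commutes with coarse translations is decaying if its fibers are analytic and bounded in such a neighborhood.

\begin{proof}[Proof of Lemma \ref{lem:M}]
In one dimension, interpolate functions linearly, and add a Lipschitz bump in each block to restore the block averages. This is a local right inverse $\ms W$ of $Q^k$ that preserves constants. So $\ms Wd=d\ms W$ defines $\ms W$ on $1$-forms. Tensor products give a local right inverse in four dimensions that commutes with $d$ and has norm at most $Cn^{2-i}$ on $i$-forms. Put $\M_k=(1-\ms P_k)\ms W$. The three identities follow from $Q^k\ms P_k=0$ and $(1-\ms WQ^k)A\in\ker Q^k$.

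To see that $\ms P_k$ is decaying, work in the fiber over $\theta$. Let $\Pi_*$ project onto the exact forms with momenta $\theta^j$, $j\ne0$. These momenta are at distance at least $\pi/n$ from $0$, so $\Pi_*$ is analytic and bounded. The restriction $Q_0$ of $Q^k$ to $j=0$ has a bounded analytic inverse on $2$-forms and commutes with $d$. Hence $T=(1-Q_0^{-1}Q^k)\Pi_*$ is a bounded analytic projection onto $d(\ker Q^k)$. For real $\theta$,
\[
\ms P_k=T(T+T^*-1)^{-1},\qquad(T+T^*-1)^2\ge1 .
\]
So $\ms P_k$ is analytic and bounded in a uniform neighborhood. At $\theta=0$, exact forms have no component with $j=0$. Thus $\ms P_k$ annihilates constants, and $\M_kQ^k=1-\ms P_k$ shows that $\M_k$ preserves them.

Finally, $\|\nabla\omega\|^2=\|d\omega\|^2+\|d^*\omega\|^2$. We have $d\M_k=\ms Wd$. The range of $d^*\M_k$ is orthogonal to $\ker Q^k$, so $d^*\M_k=(Q^k)^*d^*\ms W^*\M_k$. Both operators have norm at most $C/n$.
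\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:D}]
The recursion says that $D_{j+1}^{-1}=1+qD_j^{-1}q^*$, and $qq^*=\ell^{-1}$. With $a_k=\sum_{i<k}\ell^{-i}$, this gives
\begin{equation}\label{eq:Dinv}
D_k(\theta)^{-1}=a_k+\sum_j\hat q_j^2\,\big(nD_0(\theta^j)\big)^{-1}.
\end{equation}
The claims about $D_0$ are immediate. They show that the terms with $j\ne0$ sum to a bounded analytic function, and that $|D_k^{-1}|\le C/|\theta|$. Write $D_k^{-1}=\hat q_0^2\,\Theta^{-1}+B$, where $\Theta=nD_0(\theta/n)=i\gamma\cdot\theta+O(|\theta|^2)$. Then $D_k=(\hat q_0^2+\Theta B)^{-1}\Theta$ is analytic near $0$, with the stated expansion. For $k\ge1$ we have $\re D_k^{-1}\ge1$. This gives uniform analyticity away from $0$, and also $\re D_k\ge D_k^*D_k\ge c|\theta|^2$.

Put $\bar q=q^{k'-k}$. The recursion gives
\[
\HH=D_k^{-1}\bar q^*D_{k'},\qquad\bar q\HH=1-a_{k'-k}D_{k'}.
\]
Use the Fourier decomposition above with $L$ in place of $n$. By the first identity, the component $j\ne0$ of the kernel of $\HH$ is analytic in $\theta$ and bounded by $CL^{-3/2}|\hat q_j|/|j|$, which is summable. By the second, the component $j=0$ is analytic and $O(L^{-3/2})$. This proves the first bound in \eqref{eq:H}. With initial level $0$, it shows that $\dot D_k$ is decaying. At $\theta=0$ only the component $j=0$ survives, and this gives $\dot D_k(0)=1$.

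Finally, $\|\nabla D_k^{-1}\|\le C$, $\|\bar q^*\|=L^{-1/2}$ and $\|\nabla\bar q^*\|\le CL^{-1}$. These give the other two bounds in \eqref{eq:H}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKM} S. Adams, R. Koteck\'y and S. M\"uller, Strict convexity of the surface tension for non-convex potentials, preprint (2016).
\bibitem{Ba} T. Ba{\l}aban, Renormalization group approach to lattice gauge field theories I, II, \emph{Comm. Math. Phys.} 109 (1987), 249--301 and 116 (1988), 1--22; Large field renormalization I, II, ibid. 122 (1989).
\bibitem{BOS} T. Ba{\l}aban, M. O'Carroll and R. Schor, Block renormalization group for Euclidean fermions, \emph{Comm. Math. Phys.} 122 (1989).
\bibitem{BCHZ} B. Bringmann, S. Cao, M. Hairer and W. Zhao, Construction of the 2D non-Abelian Yang--Mills--Higgs measure via stochastic quantisation, arXiv:2611.03640.
\bibitem{BY} D. Brydges and H.-T. Yau, Grad $\varphi$ perturbations of massless Gaussian fields, \emph{Comm. Math. Phys.} 129 (1990).
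\bibitem{CC} S. Cao and S. Chatterjee, A state space for 3D Euclidean Yang--Mills theories, \emph{Comm. Math. Phys.} 405 (2024), Paper 3.
\bibitem{Di} J. Dimock, Ultraviolet stability for QED in $d=3$, arXiv:2009.01156.
\bibitem{Fe} P. Federbush, A phase cell approach to Yang--Mills theory III, \emph{Comm. Math. Phys.} 110 (1987), 293--309.
\bibitem{GK} K. Gaw\c{e}dzki and A. Kupiainen, Gross--Neveu model through convergent perturbation expansions, \emph{Comm. Math. Phys.} 102 (1985).
\bibitem{GW} D. J. Gross and F. Wilczek, Ultraviolet behavior of non-Abelian gauge theories, \emph{Phys. Rev. Lett.} 30 (1973).
\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, \emph{Comm. Math. Phys.} 103 (1986), 491--498.
\bibitem{Lu} M. L\"uscher, Construction of a selfadjoint, strictly positive transfer matrix for Euclidean lattice gauge theories, \emph{Comm. Math. Phys.} 54 (1977), 283--292.
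\bibitem{MRS} J. Magnen, V. Rivasseau and R. S\'en\'eor, Construction of $YM_4$ with an infrared cutoff, \emph{Comm. Math. Phys.} 155 (1993).
\bibitem{Ni} N. K. Nielsen, Asymptotic freedom as a spin effect, \emph{Amer. J. Phys.} 49 (1981).
\bibitem{OP} E. Olivieri and P. Picco, Cluster expansion for $d$-dimensional lattice systems and finite-volume factorization properties, \emph{J. Stat. Phys.} 59 (1990).
\bibitem{Po} H. D. Politzer, Reliable perturbative results for strong interactions?, \emph{Phys. Rev. Lett.} 30 (1973).
\bibitem{Wi} K. G. Wilson, Quarks and strings on a lattice, in \emph{New Phenomena in Subnuclear Physics}, Plenum, 1977.
\bibitem{ZG} P. Zgliczy\'nski and M. Gidea, Covering relations for multidimensional dynamical systems, \emph{J. Differential Equations} 202 (2004).
\bibitem{R1} \emph{Analytical tensor RG studies for nonlinear sigma model in two dimensions: first steps}, arXiv:2612.09847.
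\bibitem{R2} \emph{Asymptotic freedom in covariant loop quantum gravity}, arXiv:2612.40411.
\end{thebibliography}

\end{document}
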